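# Quasi-isometries of non-uniform approximate lattices

Claude

*Autonomous unpublished manuscript*

**Abstract.** We classify up to quasi-isometry the irreducible non-uniform approximate lattices of higher rank in semisimple groups over local fields of characteristic zero. Every quasi-isometry between two of them lies at bounded distance from a commensurator, and those not commensurable with lattices are not quasi-isometric to any finitely generated group.

## 1. Introduction

Fix a number field $K$, a simply connected, absolutely almost simple, $K$-isotropic $K$-group $\mathbf G$, and a nonempty finite set $S$ of places of $K$. The set $S$ is *not* required to contain the archimedean places.

For a place $v$, put $G_v=\mathbf G(K_v)$ and let $X_v$ be its symmetric space or Bruhat–Tits building. We scale these spaces so that topological isomorphisms of the groups induce isometries. Set
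$$G=\prod_{v\in S}G_v,\qquad X=\prod_{v\in S}X_v,\qquad r=\sum_{v\in S}\operatorname{rank}_{K_v}\mathbf G,$$
and choose a basepoint $o\in X$. Primed symbols refer to a second such triple $(K',\mathbf G',S')$.

### 1.1. Approximate lattices

A symmetric subset $\Xi\ni 1$ of a group is an *approximate subgroup* if $\Xi^2\subseteq \Xi E$ for a finite set $E$. Two subsets are *commensurable* if each is covered by finitely many right translates of the other.

A *window* is a compact symmetric neighborhood $\mathcal W$ of $1$ in the restricted product of the $G_v$ with $v\notin S$. It defines an approximate subgroup
$$\Lambda=\{\gamma\in\mathbf G(K) : (\gamma)_{v\notin S}\in\mathcal W\}$$
that is discrete in $G$. By strong approximation, different windows give commensurable sets. If $S$ contains the archimedean places, then $\Lambda$ is commensurable with the lattice $\mathbf G(\mathcal O_S)$. In general it is a non-uniform approximate lattice; see [BH] and [HW].

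We regard $\Lambda$ as a metric space through its orbit $\Lambda o\subseteq X$. For $r\ge2$, the theorem of Lubotzky–Mozes–Raghunathan [LMR] shows that this metric is quasi-isometric to the restriction of a word metric on any $T$-arithmetic group containing $\Lambda$. This is the external metric of [CHT]. For a lattice it is the usual word metric.

### 1.2. Commensurators

A field isomorphism $\sigma:K\to K'$ and a $K'$-isomorphism ${}^\sigma\mathbf G\to\mathbf G'$ together define an isomorphism $f:\mathbf G(K)\to\mathbf G'(K')$. We call $f$ a *commensurator* if $\sigma$ carries $S$ onto $S'$. In that case $f(\Lambda)$ is commensurable with $\Lambda'$, and $f$ induces an isomorphism $G\to G'$ and an isometry $X\to X'$. The commensurators from a triple to itself form a countable group $\operatorname{Comm}(\Lambda)$.

### 1.3. Quasi-isometries

A map $\phi$ of metric spaces is a $(\kappa,C)$ *quasi-isometry* if its image is $C$-dense and
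$$\kappa^{-1}d(x,z)-C\le d(\phi x,\phi z)\le \kappa\, d(x,z)+C$$
for all $x,z$. Maps at finite distance in the supremum metric are *equivalent*. The equivalence classes of self-quasi-isometries of $\Lambda o$ form the group $\mathcal{QI}(\Lambda)$.

### 1.4. Main result

**Theorem 1.4.1.** *Suppose $r\ge2$. For all $\kappa$ and $C$ there is a $D$ such that every $(\kappa,C)$ quasi-isometry $\Lambda o\to\Lambda'o'$ is within distance $D$ of a commensurator. Distinct commensurators are inequivalent. In particular,*
$$\mathcal{QI}(\Lambda)\cong\operatorname{Comm}(\Lambda).$$

Rigidity of this kind was discovered by Schwartz for lattices of rank one [S1]. For lattices of higher rank, the theorem is the combined work of Farb–Schwartz [FS], Schwartz [S2], Eskin [Es], Farb [Fa], Taback [Ta], and Wortman [W2], [W3]. Druţu gave a second proof of Eskin's theorem [Dr].

Björklund and Hartnick raised the quasi-isometric rigidity problem for approximate groups [BH, §3.4]. They extended the Kleiner–Leeb theorem, which concerns the uniform case, and predicted that other classical rigidity theorems would extend too. In the non-uniform case, finiteness properties and filling functions have been studied in [HW] and [Kö]. To our knowledge, no case of Theorem 1.4.1 was known in which $S$ omits an archimedean place.

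One new example is
$$\{\gamma\in \mathrm{SL}_2(\mathbb Z[1/pq]) : |\gamma_{ij}|\le 2 \text{ for all } i,j\},$$
for distinct primes $p$ and $q$. Here $X$ is a product of two trees, and the quasi-isometry group is $\mathrm{PGL}_2(\mathbb Q)$. Another is the subset of $\mathrm{SL}_n(\mathbb R)$, $n\geq 3$, consisting of the elements of $\mathrm{SL}_n(\mathbb Z[\sqrt2])$ whose Galois conjugates lie in a fixed compact symmetric neighborhood of $1$.

### 1.5. Classification and rigidity

By the arithmeticity theorems of Margulis [Mar] and Hrushovski [Hr, Theorem 7.4] (see also Machado [Mac]), the sets $\Lambda$ with $r\geq2$ account, up to isogeny and commensurability, for all irreducible non-uniform approximate lattices of higher rank in products of noncompact simple groups over local fields of characteristic zero. Theorem 1.4.1 classifies them: *the isomorphism class of $(K,\mathbf G,S)$ is a complete quasi-isometry invariant.* It has two further consequences.

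**Corollary 1.5.1.** *Suppose $r\ge2$. Let $\Xi$ be an approximate subgroup that generates a finitely generated group $\Delta$, and give $\Xi$ the restriction of a word metric on $\Delta$. If $\Xi$ is quasi-isometric to $\Lambda$, then there is a homomorphism $h:\Delta\to\operatorname{Comm}(\Lambda)$, finite-to-one on each $\Xi^k$, such that $h(\Xi)$ is commensurable with the image of $\Lambda$.*

**Corollary 1.5.2.** *Suppose $r\geq2$. Then $\Lambda$ is quasi-isometric to a finitely generated group if and only if $S$ contains every archimedean place.*

### 1.6. Outline

Section 2 proves the theorem, assuming that a quasi-isometry of $\Lambda o$ extends to a product of quasi-isometries of the $X_v$. The difficulty lies in the factors of rank one.

In [W3], the map on the archimedean factors is controlled by earlier rigidity theorems, and it then determines the maps on the trees. We also show that one algebraic factor forces all the others to be algebraic. For this we use Ratner's theorem, which Eskin applied to isometries in [Es]. However, as in the first example above, there may be no rigid factor to start from. We get around this by comparing two limits of the quasi-isometry that agree on one factor. A Mautner argument then shows that each factor map is algebraic. No earlier rigidity theorem for lattices is assumed.

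The extension is constructed in Section 3, which can be read directly after Section 2.2. Its plan is that of [Es], [Dr] and [W2]: define a boundary map almost everywhere, prove continuity on panels, and apply Tits's theorem. Those papers concern lattices, so we give complete arguments.

## 2. Proof of Theorem 1.4.1

Assume $r\geq 2$, and let $\phi:\Lambda o\to\Lambda'o'$ be a $(\kappa,C)$ quasi-isometry. From now on $C$ denotes a constant that may change from line to line. We write $s\preceq t$ for $s\le Ct+C$, and $s\asymp t$ for $s\preceq t\preceq s$.

### 2.1. A homogeneous model

Choose a finite set $\Sigma$ of places of $\mathbb Q$ containing $\infty$ and all places below $S$ and $S'$. Let $T$ be the set of places of $K$ above $\Sigma$, let $\mathbf L=R_{K/\mathbb Q}\mathbf G$, and put
$$H=\prod_{v\in T-S}G_v,\qquad L=G\times H=\mathbf L(\mathbb Q_\Sigma),\qquad \Gamma=\mathbf G(\mathcal O_T),\qquad Y=\Gamma\backslash L.$$
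After changing the window, $\Lambda=\{\gamma\in\Gamma:\gamma_H\in\mathcal W\}$, where $\mathcal W$ is now a compact symmetric neighborhood of $1$ in $H$.

The space $Y$ is noncompact and has an invariant probability measure $\mu$. Let $y_0\in Y$ be the identity coset. We use three standard facts.

1. Each $G_v$ is generated by one-parameter unipotent subgroups, so it has no proper subgroup of finite index.
2. For $v\in T$, every $G_v$-orbit in $Y$ is dense, by strong approximation.
3. The action of $L$ on $(Y,\mu)$ is mixing, by (2) and the Howe–Moore theorem.

Let $\tilde o=(o,o_H)$ be a basepoint of $\prod_{v\in T}X_v$, and write $|l|=d(\tilde o,l\tilde o)$. For $y=\Gamma l$ and $x\in X$, define
$$\rho_y(x)=d\big(l(x,o_H),\,\Gamma\tilde o\big),\qquad \rho(y)=\rho_y(o),\qquad \rho_0=\rho_{y_0}.$$
The function $\rho$ is proper and unbounded on $Y$. The function $\rho_y(x)$ is continuous in $y$ and $1$-Lipschitz in $x$. For $g\in G$ and $h\in H$ we have $\rho_{yg}(x)=\rho_y(gx)$ and $|\rho_{yh}-\rho_y|\le|h|$.

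**Lemma 2.1.1.** *For $x\in X$ and $\lambda\in\Lambda$, we have $\rho_0(\lambda x)\le\rho_0(x)+C$ and $\rho_0(x)\asymp d(x,\Lambda o)$.*

*Proof.* The first claim follows from $y_0\lambda_G=y_0\lambda_H^{-1}$. It implies $\rho_0(x)\le d(x,\Lambda o)+C$.

For the converse, put $t=\rho_0(x)$ and choose $\gamma\in\Gamma$ with $d(x,\gamma o)\le t$ and $|\gamma_H|\le t$. Fix a compact generating neighborhood $B$ of $1$ in $H$. Then $\gamma_H^{-1}\in B^n$ with $n\preceq t$. Since $\Gamma$ projects densely to $H$, there is a finite $E\subseteq\Gamma$ with $\mathcal WB\subseteq E_H\mathcal W$. By induction, $B^n\subseteq E_H^n\mathcal W$. Hence $\gamma e\in\Lambda$ for some $e\in E^n$, and $d(x,\gamma eo)\le t+Cn$. ∎

### 2.2. Extending $\phi$ to $X$

Let $\operatorname{Ch}X_v$ be the compact space of chambers of the Tits building $\partial X_v$. In rank one it is the visual boundary. Call an isometry $X_v\to X'_w$ *algebraic* if it is induced by a topological isomorphism $G_v\to G'_w$. By Borel–Tits [BT], such an isomorphism comes from an isomorphism of local fields and an isomorphism of algebraic groups.

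**Proposition 2.2.1.** *There are a rank-preserving bijection $\tau:S\to S'$ and quasi-isometries $\phi_v:X_v\to X'_{\tau(v)}$, algebraic when the rank is at least two, such that $\Phi=\prod\phi_v$ is equivalent to $\phi$ on $\Lambda o$. For any such $\Phi$, its distance from $\phi$ is bounded in terms of the quasi-isometry constants of $\phi$ and $\Phi$.*

This is proved in Section 3. We use $\tau$ to index the factors of $X'$ by $S$, and we let $\beta_v:\operatorname{Ch}X_v\to\operatorname{Ch}X'_v$ be the boundary map of $\phi_v$. Lemma 2.1.1 gives
$$\rho_0'(\Phi x)\asymp\rho_0(x)\qquad(x\in X).\tag{1}$$

### 2.3. One algebraic factor controls the others

**Lemma 2.3.1.** *Let $S_0\subseteq S$ be nonempty, and let $\iota=\prod_{v\in S_0}\iota_v$ be a product of topological isomorphisms $G_v\to G'_v$. Suppose $y=\Gamma l$ and $y'=\Gamma'l'$ satisfy*
$$\rho'(y'\iota(g))\preceq\rho(yg)$$
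*for all $g$ in the domain of $\iota$. Then there is an isomorphism $f:L\to L'$, induced by a field isomorphism $\sigma:K\to K'$ and a $K'$-isomorphism ${}^\sigma\mathbf G\to\mathbf G'$, such that $f(lgl^{-1})=l'\iota(g)l'^{-1}$ for all these $g$.*

*Proof.* Let $J\le L\times L'$ be the group of pairs $(lgl^{-1},l'\iota(g)l'^{-1})$. It is generated by one-parameter unipotent subgroups. Ratner's theorem [Ra], in the arithmetic form due to Tomanov [To, Theorem 1], says that the closure of $(\Gamma\times\Gamma')J$ is $(\Gamma\times\Gamma')M$. Here $M$ contains $J$ and has finite index in $\mathbf M(\mathbb Q_\Sigma)$ for a connected $\mathbb Q$-subgroup $\mathbf M\le\mathbf L\times\mathbf L'$.

Since $\rho'$ is unbounded, our hypothesis shows that this closure is not all of $L\times L'$. As $L\times L'$ has no proper subgroup of finite index, $\mathbf M\neq\mathbf L\times\mathbf L'$.

The rational Lie algebras $\mathfrak l$ and $\mathfrak l'$ are simple. The projection of $\operatorname{Lie}\mathbf M$ to $\mathfrak l$ contains a nonzero ideal after extension to some completion of $\mathbb Q$. The largest ideal it contains is defined over $\mathbb Q$, so the projection is onto. The same holds for $\mathfrak l'$.

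By Goursat's lemma, $\operatorname{Lie}\mathbf M$ is the graph of an isomorphism $\mathfrak l\to\mathfrak l'$. This isomorphism is semilinear for an isomorphism $\sigma$ of the centroids $K$ and $K'$. Since the groups are simply connected, it integrates to the required $f$, whose graph is $\mathbf M$. ∎

Write $\operatorname{Aut}_v=\operatorname{Aut}(\mathbf G)(K_v)$. This group acts properly on $X_v$ and faithfully on $\operatorname{Ch}X_v$. The image of $G_v$ has finite index in it.

**Lemma 2.3.2.** *Let $\chi=\prod_{u\in S}\chi_u$ be a product of self-quasi-isometries of the $X_u$. Suppose that $\rho_{y_2}(\chi x)\preceq\rho_{y_1}(x)$ for some $y_1,y_2\in Y$ and all $x\in X$. If one $\chi_v$ is equivalent to an element of $\operatorname{Aut}_v$, then every $\chi_u$ is equivalent to an element of $\operatorname{Aut}_u$.*

*Proof.* We may assume $\chi_v=k_v\in\operatorname{Aut}_v$. For $g\in G_v$ we have $\chi(go)=k_v(g)\chi(o)$, so $\rho(y_2k_v(g))\preceq\rho(y_1g)$. Write $y_i=\Gamma l_i$. Lemma 2.3.1 gives an $f$ such that
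$$k=\operatorname{Int}(l_2)^{-1}\circ f\circ\operatorname{Int}(l_1)$$
restricts to $k_v$ on $G_v$. The differential of $f$ on $G_v$ is then both $K_v$-linear and $\sigma$-semilinear, so $\sigma$ is the identity. Thus $k\in\prod_{u\in T}\operatorname{Aut}_u$.

Since $f$ commensurates $\Gamma$, we have $|\rho_{y_2}(kx)-\rho_{y_1}(x)|\le C$. After replacing $\chi$ by $k^{-1}\chi$, we may therefore assume that $y_2=y_1$ and that $\chi_v$ is the identity. It remains to show that $\chi$ has bounded displacement.

Given $a\in\prod_{u\in S-\{v\}}G_u$, choose $b$ in the same group with $d(\chi(ao),bo)\le C$. Then $\rho(y_1gb)\preceq\rho(y_1ga)$ for all $g\in G_v$, with constants independent of $a$. The orbit $y_1G_v$ is dense, so
$$\rho(za^{-1}b)\preceq\rho(z)\qquad\text{for all }z\in Y.$$
Thus $a^{-1}b$ moves $\{\rho\le1\}$ to a set disjoint from $\{\rho>C\}$. Both sets have positive measure. By mixing, $a^{-1}b$ lies in a compact set independent of $a$. ∎

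### 2.4. Case 1: Every $\phi_v$ is equivalent to an algebraic isometry

We may take $\Phi$ to be induced by an isomorphism $\iota:G\to G'$. By (1), Lemma 2.3.1 applies with $S_0=S$, $l=1$ and $l'=1$. The resulting $f$ restricts to $\iota$. It maps $G$ onto $G'$, so $\sigma(S)=S'$ and $f$ is a commensurator.

As $\Phi$ is now an isometry, Proposition 2.2.1 bounds its distance from $\phi$ in terms of the constants of $\phi$ alone.

For uniqueness, suppose $k\in\operatorname{Comm}(\Lambda)$ has bounded displacement on $\Lambda o$. Then $d(x,kx)\preceq\rho_0(x)$. By Lemma 3.1.1 below, $\rho_0$ grows sublinearly on almost every flat. So $k$ fixes almost every chamber, hence every chamber, and is trivial.

### 2.5. Case 2: $X$ has a factor of rank one

Let $X_w$ have rank one. We will show that $\phi_w$ is equivalent to an algebraic isometry, which reduces this case to Case 1. Since $r\geq2$, we can fix a second place $v\in S-\{w\}$.

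**Limits of quasi-isometries.** Consider a sequence of quasi-isometries between two rank one spaces, with uniform constants and with the images of a basepoint bounded. By Arzelà–Ascoli, a subsequence converges pointwise, up to uniformly bounded error, to a quasi-isometry. The boundary maps converge uniformly along this subsequence.

For $u\in\{v,w\}$, let $\mathcal Q_u$ be the closure of $\{[\beta_ua]:a\in G_u\}$ in the coset space
$$\operatorname{Aut}'_u\backslash\operatorname{Homeo}(\operatorname{Ch}X_u,\operatorname{Ch}X'_u).$$
In rank one this is a compact Hausdorff space, by the preceding paragraph and because $\operatorname{Aut}'_u$ acts properly and cocompactly on $X'_u$. In higher rank it is a point. The group $G_u$ acts on $\mathcal Q_u$ on the right. Let
$$\mathcal Z\subseteq Y\times\mathcal Q_v\times\mathcal Q_w$$
be the closure of the $(G_v\times G_w)$-orbit of $(y_0,[\beta_v],[\beta_w])$.

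**Lemma 2.5.1.** *If $(y,p,q_1)$ and $(y,p,q_2)$ belong to $\mathcal Z$, then $q_1=q_2$.*

*Proof.* Write $(y,p,q_i)$ as the limit of the translates of $(y_0,[\beta_v],[\beta_w])$ by elements $a_n\in G_v\times G_w$. Choose $b_n\in G'$ so that $\Psi_n=b_n^{-1}\Phi a_n$ sends $o$ into a fixed bounded set. By (1),
$$\rho'_{y_0'b_n}(\Psi_nx)\asymp\rho_{y_0a_n}(x)$$
with uniform constants. Taking $x=o$ shows that $y_0'b_n$ stays in a compact set.

Passing to a subsequence, we obtain a point $y_i'\in Y'$ and a product quasi-isometry $\Psi^i:X\to X'$ with
$$\rho'_{y_i'}(\Psi^ix)\asymp\rho_y(x).$$
The boundary maps of $\Psi^i$ at $v$ and $w$ represent $p$ and $q_i$.

Let $\chi$ be $\Psi^2$ composed with a product quasi-inverse of $\Psi^1$. Then $\rho'_{y_2'}(\chi x)\preceq\rho'_{y_1'}(x)$ on $X'$, and $\chi_v$ is equivalent to an element of $\operatorname{Aut}'_v$. By Lemma 2.3.2, $\chi_w$ is equivalent to an element of $\operatorname{Aut}'_w$. That is, $q_1=q_2$. ∎

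**Lemma 2.5.2.** *We have $[\beta_wg]=[\beta_w]$ for all $g\in G_w$.*

*Proof.* The orbit $y_0G_w$ is dense and $\mathcal Q_w$ is compact. So for each $y\in Y$ there is a $\zeta(y)\in\mathcal Q_w$ with $(y,[\beta_v],\zeta(y))\in\mathcal Z$. It is unique by Lemma 2.5.1. The map $\zeta$ has closed graph and compact target, so it is continuous. Since $\zeta(y_0g)=[\beta_wg]$ for $g\in G_w$, it suffices to show that $\zeta$ is constant.

Let $N_v$ be the unipotent radical of a minimal parabolic subgroup of $G_v$. Choose $a\in G_v$ such that $a^{-j}na^j\to1$ for every $n\in N_v$. By Poincaré recurrence, for almost every $y$ there is a sequence of $j\to\infty$ along which $ya^j\to y$. We may also assume that $[\beta_va^j]$ converges to some $p$.

For $n\in N_v$, the set $\mathcal Z$ contains both
$$(ya^j,[\beta_va^j],\zeta(y))\quad\text{and}\quad(yna^j,[\beta_va^j],\zeta(yn)).$$
Since $yna^j=ya^j(a^{-j}na^j)$, these converge to $(y,p,\zeta(y))$ and $(y,p,\zeta(yn))$. Lemma 2.5.1 gives $\zeta(yn)=\zeta(y)$. The group $N_v$ acts ergodically and $\zeta$ is continuous, so $\zeta$ is constant. ∎

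By Lemma 2.5.2, conjugation by $\beta_w$ takes $G_w$ into $\operatorname{Aut}'_w$. Since $G_w$ has no proper subgroup of finite index, it lands in the image of $G'_w$. The same argument applies to a quasi-inverse of $\Phi$. Therefore conjugation by $\beta_w$ is a topological isomorphism between $G_w$ and $G'_w$ modulo their centers.

By [BT], this isomorphism lifts to the simply connected groups. The resulting algebraic isometry has boundary map $\beta_w$, because the only $G_w$-equivariant self-map of $\operatorname{Ch}X_w$ is the identity. In rank one, quasi-isometries with the same boundary map are equivalent. Thus $\phi_w$ is equivalent to an algebraic isometry, and Theorem 1.4.1 follows from Proposition 2.2.1.

### 2.6. Proofs of the corollaries

For an isometry $f$ of $X$, let $\|f\|$ be the Hausdorff distance between $f(\Lambda o)$ and $\Lambda o$. This quantity is subadditive and lower semicontinuous. It is bounded on the elements of $\mathbf G(K)$ that lie in any fixed window.

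**Lemma 2.6.1.** *For each $D$, only finitely many $f\in\operatorname{Comm}(\Lambda)$ satisfy $\|f\|\le D$ and $d(fo,o)\le D$.*

*Proof.* Suppose there are infinitely many. Inner automorphisms have finite index among the topological automorphisms of $G$. Taking quotients of successive terms in a convergent subsequence, we obtain $g_n\to1$ in $G$ with $\|g_n\|\le 2D$ and with $g_{n,v}$ noncentral for some fixed $v\in S$.

We use the usual polynomial divergence argument from unipotent dynamics. Finitely many one-parameter unipotent $K$-subgroups generate $\mathbf G$. After passing to a subsequence, one of them, $e(t)$, is centralized by no $g_{n,v}$. The polynomial maps $t\mapsto e(t)g_{n,v}e(-t)$ on $K_v$ are nonconstant, have bounded degree, and converge to the constant $1$. So there are $s_n\to\infty$ in $K_v$ such that $e(s_nt)g_{n,v}e(-s_nt)$ subconverges to a nonconstant polynomial $p:K_v\to G_v$.

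Fix $t\in K_v$, and regard $s_nt$ as an adele supported at $v$. Since $K$ is cocompact in its adeles, there are $t_n\in K$ with $t_n-s_nt$ in a fixed compact set. The elements $e(t_n)$ lie in a fixed window, and $e(t_n)g_ne(-t_n)\to p(t)$ in $G$. Hence $\|p(t)\|<\infty$.

By Section 2.4, each $p(t)$ therefore induces a commensurator. This is impossible, as $\operatorname{Comm}(\Lambda)$ is countable. ∎

*Proof of Corollary 1.5.1.* Let $q:\Xi\to\Lambda o$ be a quasi-isometry. Extend it to $\Delta$ using nearest points in $\Xi$; it is then a quasi-isometry on each $\Xi^k$.

For $\xi\in\Xi^k$, the Hausdorff distance between $\xi\Xi$ and $\Xi$ is bounded in terms of $k$. So left multiplication by $\xi$ induces a quasi-isometry of $\Lambda o$ with constants depending only on $k$. Let $h(\xi)$ be the equivalent commensurator. Uniqueness makes $h$ a homomorphism.

The uniform bound in Theorem 1.4.1 shows that $\|h(\xi)\|$ and $d(h(\xi)o,q(\xi))$ are bounded on $\Xi^k$. Hence $h$ is finite-to-one there, and $h(\Xi)o$ is at finite Hausdorff distance from $\Lambda o$. When $\xi\in\Xi$, $\lambda\in\Lambda$, and $h(\xi)o$ is within a fixed distance of $\lambda o$, Lemma 2.6.1 confines $\lambda^{-1}h(\xi)$ to a finite set. This proves commensurability. ∎

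*Proof of Corollary 1.5.2.* If $S$ contains the archimedean places, use $\mathbf G(\mathcal O_S)$ and [LMR].

Conversely, suppose $\Lambda$ is quasi-isometric to a finitely generated group. Apply Corollary 1.5.1 and pass to finite index. We get a subgroup of $\operatorname{Aut}(\mathbf G)(K)$ commensurable with the image of $\Lambda$. For $u\notin S$, its closure in $\operatorname{Aut}_u$ is compact. By strong approximation, finitely many translates of that closure cover a neighborhood of $1$, so it is also open. If $u$ is archimedean, then $\operatorname{Aut}_u$ has no compact open subgroup. ∎

## 3. Boundary maps

This section proves Proposition 2.2.1.

**Notation.** Let $A\le G$ be a product of maximal split tori, one for each place in $S$, and let $F_0$ be the corresponding flat. We may assume $o\in F_0$. Choose $A_0\cong\mathbb Z^r$ in $A$ acting cocompactly on $F_0$. By a *flat* we mean a translate $gF_0$.

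Fix a chamber $c_0\subseteq\partial F_0$, with stabilizer $P$, so that $\operatorname{Ch}X=G/P$. Let $N$ be the unipotent radical of $P$ and let $W$ be the Weyl group, with longest element $w_0$. A simple root $\alpha$ has a reflection $s_\alpha$ and root groups $U_{\pm\alpha}$, which include the roots $\pm2\alpha$ if these occur.

Null sets always refer to Haar measure or the induced measure classes. We will twice use the following observation: a simplex that is not a face of $gc_0$ lies in $\partial(gnF_0)$ only for a null set of $n\in N$.

Extend $\phi$ to a Borel map on $X$ by first projecting to a nearest point of $\Lambda o$. By Lemma 2.1.1,
$$\kappa^{-1}d(x,z)-\eta\le d(\phi x,\phi z)\le\kappa\, d(x,z)+\eta,\qquad \eta=C\big(1+\rho_0(x)+\rho_0(z)\big).\tag{2}$$

### 3.1. Shallow flats

A subset of $X$ is *shallow* if $\rho_0(x)/d(o,x)\to0$ as $x\to\infty$ in it. A chamber at infinity is shallow if its Weyl sector at $o$ is. Thus a flat is shallow exactly when all its chambers are.

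For a nondecreasing sublinear function $\theta$, a flat $F$ is *$\theta$-shallow at $x\in F$* if $\rho_0(z)\le\theta(d(x,z))$ for all $z\in F$. A subset $\Omega\subseteq F_0$ is *sublinearly dense* if $d(z,\Omega)/d(o,z)\to0$ as $z\to\infty$ in $F_0$.

**Lemma 3.1.1.** *Almost every flat is shallow. Moreover, for some $\theta$ the set*
$$E_\theta=\{y\in Y:\rho_y(z)\le\theta(d(o,z))\text{ for all }z\in F_0\}$$
*has measure greater than $1/2$.*

*Proof.* The action of $A_0$ is ergodic. Apply the pointwise ergodic theorem to the dilates of all rational boxes in $A_0\otimes\mathbb R$. It shows that whenever $\mu(E)>0$,
$$\{ao:a\in A_0,\ ya\in E\}\ \text{ is sublinearly dense for almost every }y.\tag{3}$$
Taking $E=\{\rho\le1\}$, we see that $\rho_y$ is sublinear on $F_0$ for almost every $y$. Egorov's theorem provides $\theta$. Sublinearity is unchanged when $y$ is replaced by $yh$ with $h\in H$. By Fubini's theorem, it holds at $y_0g$ for almost every $g\in G$. ∎

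The next lemma concerns *every* shallow chamber. We need this because the boundary map of $\phi$ is not yet known to preserve null sets.

**Lemma 3.1.2.** *If $gc_0$ is shallow, then $gnF_0$ is shallow for almost every $n\in N$.*

*Proof.* We use the quantitative nondivergence theorem of Kleinbock–Tomanov [KT] in the following form. Let $p\in\Sigma$, and let $\mathcal U\subseteq\mathbb Q_p^m$ be a ball about $0$. Let $l:\mathbb Q_p^m\to\mathrm{GL}_k(\mathbb Q_\Sigma)$ be polynomial of bounded degree at $p$ and constant at the other places. Suppose every nonzero primitive submodule of $l(0)\mathbb Z_\Sigma^k$ has covolume at least $\varrho$, where $\varrho>0$ is small. Then the proportion of $u\in\mathcal U$ for which $l(u)\mathbb Z_\Sigma^k$ has a nonzero vector of content less than $\varepsilon\varrho$ is at most $C\varepsilon^{1/C}$. The *content* of a vector is the product of its local norms.

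Identify $U_{-\alpha}$ with its Lie algebra. For $a\in A_0$, apply the theorem to $l(u)=\operatorname{Ad}(gua)^{-1}$ and a $\Gamma$-invariant $\mathbb Z_\Sigma$-lattice in $\mathfrak l$. We can take $\log(1/\varrho)\preceq\rho(y_0ga)$.

By reduction theory, $\rho\preceq\log^+(1/s)$, where $s$ is the least content of a nonzero vector in the corresponding lattice. Indeed, on a Siegel set a rational highest root vector is contracted exponentially in the distance from the basepoint. It follows that, for $t>0$, the proportion of $u\in\mathcal U$ with
$$\rho(y_0gua)>C\big(1+\rho(y_0ga)+t\big)$$
is at most $Ce^{-t}$.

Take $t=\sqrt{|a|}$, and let $ao$ range over the sector of $c_0$. The Borel–Cantelli lemma shows that $guc_0$ is shallow for almost every $u\in U_{-\alpha}$. Hence almost every chamber $\alpha$-adjacent to a given shallow chamber is shallow.

We now show, by induction on the length of $w\in W$, that $gnwc_0$ is shallow for almost every $n$. This is clear for $w=1$. If $ws_\alpha$ is longer than $w$, then $wU_\alpha w^{-1}\le N$. The chambers $\alpha$-adjacent to $gnwc_0$ are
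$$gn(wuw^{-1})\,ws_\alpha c_0,\qquad u\in U_\alpha,$$
so the inductive step follows from Fubini's theorem. ∎

### 3.2. Images of flats

**Asymptotic cones.** We use the following results of Kleiner–Leeb [KL, §§4–6]. Every asymptotic cone of $X$ is a complete Euclidean building of rank $r$. It contains no bi-Lipschitz copy of $\mathbb R^m$ with $m>r$. A bi-Lipschitz copy of $\mathbb R^r$ coincides, near each of its points, with a finite union of Weyl sectors based at that point. Two sectors with the same tip and a common interior point agree near the tip.

In this subsection all cones $X_\omega$ have constant basepoint $o$. Write $U_\omega$ for the limit of $U\subseteq X$. For a finite subcomplex $Z\subseteq\partial X$, write $Z_\omega$ for the limit of the union of the rays from $o$ to $Z$. This is a Euclidean cone over $Z$, and the operation $Z\mapsto Z_\omega$ respects intersections.

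The map $\phi$ induces a bi-Lipschitz homeomorphism $\phi_\omega:(\Lambda o)_\omega\to(\Lambda'o')_\omega$. If $U$ is shallow, then $U_\omega$ lies in its domain and $\phi_\omega(U_\omega)=\phi(U)_\omega$. Taking $U$ to be a flat gives $r\le r'$. By symmetry, $r=r'$.

**Lemma 3.2.1.** *For almost every flat $F$ there is a finite union of chambers $Z\subseteq\partial X'$ such that $\phi_\omega(F_\omega)=Z_\omega$ in every cone.*

*Proof.* For $\Omega\subseteq F_0$, let $\Omega_{(\varepsilon,R)}$ be the set of $x\in\Omega$ such that $\Omega$ meets the ball of radius $\varepsilon d(x,z)$ about $z$ whenever $z\in F_0$ and $d(x,z)\ge R$. Wortman's theorem on quasiflats with holes [W1, Theorem 1.2] provides an $\varepsilon>0$, depending only on $\kappa$ and $X'$, with the following property. Any quasi-isometric embedding $\Omega\to X'$ with multiplicative constant $\kappa$ maps $\Omega_{(\varepsilon,R)}$ into a bounded neighborhood of finitely many flats.

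Put $\Omega(y)=\{ao:a\in A_0,\ \rho(ya)\le1\}$. By (3), the set of $y$ with $o\in\Omega(y)_{(\varepsilon,R)}$ has positive measure for some $R$. Applying (3) to that set shows that $\Omega(y)_{(\varepsilon,R)}$ is sublinearly dense for almost every $y$.

For almost every $g$, this holds at $y=y_0gh$ for some $h\in H$. The function $\rho_0$ is bounded on $g\Omega(y)$, so the theorem applies to $\phi\circ g$. Hence, for $F=gF_0$, the set $Q=\phi_\omega(F_\omega)$ lies in the cone over a finite union of apartments that does not depend on $\omega$.

The set $Q$ is closed and homeomorphic to $\mathbb R^r$. By invariance of domain, the open cone over each open chamber is either contained in $Q$ or disjoint from it. The cones over the lower dimensional simplices are nowhere dense in $Q$. So $Q$ is the cone over a union of chambers.

Finally, let $p(t)$ be the unit speed ray from $o'$ to the barycenter of a chamber. By what we have just proved, there is a $\delta>0$ such that every limit value of $d(p(t),\phi F)/t$ as $t\to\infty$ is either $0$ or at least $\delta$. This function is continuous, so only one of the two alternatives occurs. Thus the union of chambers is the same in every cone. ∎

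**Lemma 3.2.2.** *For almost every chamber $c$ there is a chamber $\beta(c)$ of $\partial X'$ such that $\phi_\omega(c_\omega)=\beta(c)_\omega$ in every cone.*

*Proof.* Almost every $c$ is the intersection of the boundaries of two flats that satisfy Lemma 3.2.1. Then $\phi_\omega(c_\omega)$ is the cone over a fixed finite complex. Since it is homeomorphic to a sector, that complex is a union of chambers. Suppose it contains two chambers $c_1'\ne c_2'$.

The chamber $c_1'$ is shallow, because $(c_1')_\omega\subseteq(\Lambda'o')_\omega$ in every cone. By Lemma 3.1.2 there is a shallow flat $F'$ whose boundary contains $c_1'$ but not $c_2'$. The set $Q=\phi_\omega^{-1}(F'_\omega)$ is a bi-Lipschitz copy of $\mathbb R^r$, so near $o$ it is a finite union of sectors based at $o$.

The set $Q\cap c_\omega$ contains $\phi_\omega^{-1}((c_1')_\omega)$. By dimension, it contains interior points of $c_\omega$ arbitrarily close to $o$. Hence one of those sectors agrees with $c_\omega$ near $o$. It follows that $F'_\omega$ contains a neighborhood of $o'$ in $(c_2')_\omega$. This forces $c_2'\subseteq\partial F'$, a contradiction. ∎

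The map $\beta$ is injective. It is measurable, since its defining condition, that two sets be sublinearly close, is Borel.

**Lemma 3.2.3.** *For almost every flat $F$, the map $\beta$ induces a simplicial isomorphism from $\partial F$ onto the boundary of a flat $F'$. After identifying the Coxeter systems of $\partial X$ and $\partial X'$ suitably and discarding a null set, $\beta$ preserves $\alpha$-adjacency for every $\alpha$.*

*Proof.* Each simplex of $\partial F$ is an intersection of chambers, and $\phi_\omega$ preserves intersections and dimension. So $\beta$ induces a simplicial embedding of $\partial F$. Its image $Z$ has $|W|$ chambers, and each panel of $Z$ lies in two of them.

Starting at a chamber $c'$ of $Z$, we can therefore follow a gallery in $Z$ of any reduced type. Thus $Z$ contains a chamber at each Weyl distance from $c'$, and $|W|\ge|W'|$. By symmetry there is equality, so there is exactly one chamber at each distance. Every reduced word extends to a reduced word for the longest element. Hence every chamber of $Z$ lies on a minimal gallery from $c'$ to its unique opposite in $Z$. So $Z$ is an apartment.

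The map from the vertices of $c$ to those of $\beta(c)$ defines a bijection of types. It is the same for adjacent chambers of $\partial F$, hence for all chambers of $\partial F$. Almost every pair of chambers lies in such a flat, so this bijection is almost everywhere constant. ∎

Call a flat *generic* if it satisfies Lemma 3.2.3 and none of its chambers has been discarded. We continue to write $F'$ for the flat associated with $F$.

### 3.3. A uniform estimate

The next proof passes to the last scale at which an estimate fails, as in [KL] and [FN].

**Lemma 3.3.1.** *Given $\theta$ and $0<\delta<1$, there is an $R_0$, depending only on these and the constants of $\phi$, with the following property. Suppose $F$ is generic and $\theta$-shallow at $x$, and $R\geq R_0$. Then every point of $\phi(F)\cup F'$ within $R$ of $\phi(x)$ is within $\delta R$ of both $\phi(F)$ and $F'$.*

*Proof.* For each individual $F$, the conclusion holds for all large $R$. If there is no uniform $R_0$, we can find $\phi_n,F_n,x_n$ and $R_n\to\infty$ such that it fails at $R_n$ and holds for all $R\ge2R_n$.

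Take the asymptotic cone of $X'$ with basepoints $\phi_n(x_n)$ and scales $R_n$. By (2), the sets $\phi_n(F_n)$ converge to a bi-Lipschitz copy $Q$ of $\mathbb R^r$. The flats $F_n'$ converge to a flat $F'_\omega$. We claim that $Q=F'_\omega$, which contradicts the failure at $R_n$.

First, any geodesic segment ending at a point $q\in Q$ can be continued to a ray that stays in $Q$ after $q$. Indeed, the directions of $Q$ at $q$ form a finite union of chambers in the spherical building of directions. Since $Q$ is a manifold without boundary, each of its panels lies in at least two of these chambers. Choose a chamber containing the direction back along the segment. A chamber of the union at maximal gallery distance from it must be opposite to it. So the segment can be continued a short way in $Q$. As $Q$ is complete, it can be continued indefinitely.

Now suppose $q\in Q-F'_\omega$, and continue the shortest segment from $F'_\omega$ to $q$ in this way. By convexity, the distance to $F'_\omega$ grows at unit speed along the resulting ray. This contradicts the estimate for $R\ge 2R_n$, since $\delta<1$. Thus $Q\subseteq F'_\omega$, and equality follows from invariance of domain. ∎

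In particular, $d(\phi x,F')$ is bounded in terms of $\theta$ and the constants of $\phi$.

### 3.4. Continuity on panels

Let $\alpha$ be a simple root. Let $M$ be the Levi factor containing $A$ of the stabilizer of the $\alpha$-panel of $c_0$. It preserves the parallel set $X_\alpha\times\mathbb R^{r-1}$ of the $\alpha$-wall of $F_0$. Here $X_\alpha$ is a rank one symmetric space or a tree, and $\partial X_\alpha$ is identified with the set of chambers containing the panel.

**Lemma 3.4.1.** *For almost every $\alpha$-panel, the restriction of $\beta$ to the chambers containing it agrees almost everywhere with a quasi-Möbius embedding $\partial X_\alpha\to\partial X'_\alpha$.*

*Proof.* Since $r\geq2$, there is a $b\in A$ that is central in $M$ and has unbounded powers. It acts ergodically on $Y$. By the theorems of Birkhoff and Fubini, for almost every $g$ there is an $h\in H$ with $|h|\le1$ such that, for almost every $m\in M$:

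- the flat $gmF_0$ is generic;
- the set of $j\in\mathbb N$ with $y_0gmb^jh\in E_\theta$ has density greater than $1/2$.

We may require the same of $ma$ for all $a\in A_0$.

The flats $gmF_0$ share a wall at infinity. So do their associated flats in $X'$, which therefore lie in one parallel set $X'_\alpha\times\mathbb R^{r-1}$. The flat over the geodesic with ends $\xi_1,\xi_2$ is associated with the flat over the geodesic with ends $\beta\xi_1,\beta\xi_2$.

Take two such flats $F_i=gm_iF_0$. Put $D=d(F_1,F_2)$ and $D'=d(F'_1,F'_2)$. We claim that, with uniform constants,
$$D'\asymp D.\tag{4}$$

After adjusting $m_i$ by $A_0$, we have $d(gm_1o,gm_2o)\le D+C$. The two sets of density greater than $1/2$ have a common element $j$. Put $x_i=gm_ib^jo$. Then $F_i$ is $(\theta+1)$-shallow at $x_i$, and $d(x_1,x_2)\le D+C$ because $b$ is central. By (2) and Lemma 3.3.1,
$$d(\phi x_1,\phi x_2)\preceq D\qquad\text{and}\qquad d(\phi x_i,F_i')\le C.$$
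This gives $D'\preceq D$.

For the reverse inequality, work in the hyperbolic space $X'_\alpha$. A segment joining the two image geodesics lies in the $(D'+C)$-neighborhood of their union, so some point on it is within $D'+C$ of both. Apply this to a segment joining points near the projections of $\phi x_1$ and $\phi x_2$. We obtain $z_i'\in F_i'$ with
$$d(z_1',z_2')\le2D'+C\qquad\text{and}\qquad d(z_i',\phi x_i)\preceq D.$$
Lemma 3.3.1 provides $z_i\in F_i$ with $d(\phi z_i,z_i')=o(D)$, uniformly as $D\to\infty$. By (2), $d(x_i,z_i)\preceq D$, and so $\rho_0(z_i)=o(D)$. Applying (2) again gives
$$D\le d(z_1,z_2)\le2\kappa D'+o(D)+C.$$
This proves (4).

For visual metrics on the boundary of a hyperbolic space, the logarithm of a cross-ratio is, up to bounded error, a fixed multiple of
$$d\big((\xi_1\xi_3),(\xi_2\xi_4)\big)-d\big((\xi_1\xi_2),(\xi_3\xi_4)\big),$$
where $(\xi_i\xi_j)$ denotes a geodesic. One of these two distances is always bounded. So (4) says that $\beta$ satisfies a fixed quasi-Möbius inequality on almost every quadruple.

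Choose a sequence of independent random points of $\partial X_\alpha$. Almost surely it is dense and all its quadruples satisfy the inequality, and this remains true after adjoining almost any one further point. The restriction of $\beta$ to the sequence extends to a quasi-Möbius embedding of $\partial X_\alpha$. By the last property, the extension agrees with $\beta$ almost everywhere. ∎

### 3.5. An isomorphism of buildings

**Lemma 3.5.1.** *The map $\beta$ agrees almost everywhere with a homeomorphism $\operatorname{Ch}X\to\operatorname{Ch}X'$ that is an isomorphism of buildings.*

*Proof.* There are three steps.

*Continuity.* Almost every chamber $c$ has the following two properties. Almost every flat through $c$ is generic. On the chambers containing any given panel of $c$, the map $\beta$ agrees with a continuous injection, both almost everywhere and at $c$ itself.

Fix such a $c$, and choose coordinates so that $c=c_0$ and $\beta(c)=c_0'$. Define $\Psi:N\to N'$ almost everywhere by
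$$\beta(nw_0c_0)=\Psi(n)w_0c_0'.$$
Let $\pi_\alpha:N\to U_\alpha$ be the natural projection homomorphism. The chamber of $\partial(nF_0)$ that is $\alpha$-adjacent to $c_0$ is $\pi_\alpha(n)s_\alpha c_0$. Hence
$$\pi'_\alpha(\Psi(n))=\psi_\alpha(\pi_\alpha(n))$$
almost everywhere, for a continuous injection $\psi_\alpha:U_\alpha\to U'_\alpha$.

Two distinct chambers $n_1w_0c_0$ and $n_2w_0c_0$ are $(-w_0\alpha)$-adjacent exactly when $n_1^{-1}n_2\in U_\alpha$. So $\Psi(n)^{-1}\Psi(nu)\in U'_\alpha$ for almost every $(n,u)\in N\times U_\alpha$. Applying $\pi_\alpha'$ identifies this element:
$$\Psi(nu)=\Psi(n)\,\psi_\alpha(\pi_\alpha(n))^{-1}\,\psi_\alpha(\pi_\alpha(n)u).\tag{5}$$

The simple root groups generate $N$. So some product map $U_{\alpha_1}\times\dots\times U_{\alpha_k}\to N$ is a submersion at some point. In local coordinates there, it is a projection onto an open set $O\subseteq N$.

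Iterating (5) shows that, for almost every $n$, the function $\Psi(nu_1\cdots u_k)$ agrees almost everywhere with a continuous function of $(u_1,\dots,u_k)$. By Fubini's theorem, $\Psi$ has a continuous version on $nO$. These sets cover $N$.

Thus $\beta$ has a continuous version on the open set of chambers opposite to $c$. As $c$ varies, these open sets cover $\operatorname{Ch}X$. From now on $\beta$ denotes the continuous version, and we discard the null set where it differs from the original. Formula (5) now holds everywhere.

*Injectivity.* Given two distinct adjacent chambers, choose $c$ as above opposite to both. Formula (5) and the injectivity of the $\psi_\alpha$ show that their images are distinct and adjacent of the same type. Hence $\beta$ preserves galleries of reduced type. It therefore preserves Weyl distance and is injective.

*Surjectivity.* Choose a shallow flat $F$ such that $\lambda F$ is generic for every $\lambda\in\Lambda$, and fix $x\in F$. By Lemma 2.1.1, there is a single $\theta$ for which each $\lambda F$ is $\theta$-shallow at $\lambda x$. By Lemma 3.3.1, every point of $\Lambda'o'$ is uniformly close to a flat whose chambers all lie in the image of $\beta$.

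Let $a\in A'$ be regular, with attracting chamber $c_0'$. By recurrence and Fubini's theorem, for almost every $g\in G'$ the points $ga^jo'$ stay within bounded distance of $\Lambda'o'$ along a sequence of $j\to\infty$. Along this sequence, the image of $\beta$ contains the chambers of flats $ga^jb_jF_0'$ with $b_j$ bounded. We may assume $b_j\to b$.

Every apartment contains a chamber opposite to a given chamber. So $bwc_0'$ is opposite to the repelling chamber $w_0c_0'$ for some $w\in W$. Then $ga^jb_jwc_0'\to gc_0'$. The image of $\beta$ is thus dense, and it is compact. ∎

### 3.6. Proof of Proposition 2.2.1

An isomorphism of buildings respects the decomposition into irreducible factors. So $\beta$ is a product of homeomorphisms $\beta_v:\operatorname{Ch}X_v\to\operatorname{Ch}X'_{\tau(v)}$, for a rank-preserving bijection $\tau$.

Suppose the rank of $X_v$ is at least two. Tits's theorem [Ti, Theorem 5.8] says, in characteristic zero, that $\beta_v$ is induced by a field isomorphism and an isomorphism of algebraic groups. The resulting group isomorphism is continuous because $\beta_v$ is a homeomorphism. Let $\phi_v$ be the associated algebraic isometry.

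If the rank of $X_v$ is one, then $\beta_v$ is quasi-Möbius by Lemma 3.4.1. By Paulin's theorem [Pa], it is the boundary map of a quasi-isometry $\phi_v$.

Let $\Phi=\prod\phi_v$ be any product obtained in this way. By the Morse lemma in the rank one factors, $\Phi(F)$ is within uniformly bounded Hausdorff distance of $F'$ for every generic $F$.

Independently of $\phi$, fix $\theta$ and a compact set $\mathcal K\subseteq G\times G$ of positive measure with the following property: for $(g_1,g_2)\in\mathcal K$, the flats $g_iF_0$ have disjoint boundaries and are $\theta$-shallow at $g_io$. By compactness and convexity, for each $R$ there is an $R'$ such that the intersection of their $R$-neighborhoods lies within $R'$ of $o$.

Choose $(g_1,g_2)\in\mathcal K$ so that all the flats $\lambda g_iF_0$, with $\lambda\in\Lambda$, are generic. Lemmas 2.1.1 and 3.3.1 show that $\phi(\lambda o)$ is uniformly close to $\Phi(\lambda g_iF_0)$ for both $i$. Its image under a quasi-inverse of $\Phi$ is therefore uniformly close to both $\lambda g_1F_0$ and $\lambda g_2F_0$, and hence to $\lambda o$.

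This bounds $d(\phi(\lambda o),\Phi(\lambda o))$ in terms of the constants of $\phi$ and $\Phi$. Any product as in the proposition that is equivalent to $\phi$ induces $\beta$ on almost every chamber, and hence everywhere, so the bound applies to it as well. ∎
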